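\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\Sp}{\mathbb S_+}
\newcommand{\cube}{\{\pm1\}}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sos}{sos}
\DeclareMathOperator{\Var}{Var}

\title{Limits of SoS Degree Reduction with Applications to\\ Random Refutation and Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
New variables can shrink a sum-of-squares (SoS) proof and the semidefinite program that finds it. We show that over the hypercube no choice of new variables, and indeed no semidefinite relaxation, does much better than the plain SoS hierarchy. This holds all the way up to exponential size.

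Our first theorem works instance by instance. If a relaxation of size $r$ certifies a bound for a $1/r$ fraction of the sign changes of a multilinear form of degree $t$, then SoS of degree $O(t+\log r)$ certifies essentially the same bound up to a factor $O(\log n)^{t/2}$. Hence SoS lower bounds for random problems transfer to all relaxations. Strongly refuting random 3XOR with $\Delta n$ equations takes size $\exp(\Omega(n/(\Delta^2\log\Delta)))$, which is tight up to logarithmic factors in the exponent.

Our second theorem lifts linear SoS degree to exponential size with gadgets of constant size. It shows that beating $7/8$ for Max-3SAT takes size $2^{\Omega(n)}$, where the previous bound was quasi-polynomial. The cut, perfect matching and traveling salesman polytopes need size $2^{\Omega(n)}$ as well.
\end{abstract}

\tableofcontents

\section{Introduction}

Searching for a sum-of-squares proof of degree $d$ in $n$ variables takes a semidefinite program of size $n^{O(d)}$. Steurer and Tiegel~\cite{ST21} showed that new variables can lower this exponent. When a proof uses few monomials, naming them by fresh variables gives a proof of degree $3$. For clustering and robust moment estimation with order-$\ell$ moments in dimension $D$, this brought the running time from $D^{O(\ell^2)}$ down to $D^{O(\ell)}$.

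Nothing forces the new variables to be monomials. One would therefore like to know how much the best possible choice can save, in particular on the random inputs that arise in estimation. We answer this question for optimization over the hypercube, when the new variables are chosen before the objective.

\paragraph{Sum-of-squares and general relaxations.}
Let $\Sp^r$ be the cone of positive semidefinite (psd) $r\times r$ matrices. A \emph{relaxation of size $r$} is a map $B\colon\cube^n\to\Sp^r$. It \emph{certifies} the bound $f\le\gamma$ if there is a matrix $A\in\Sp^r$ with
\[
\gamma-f(y)=\tr\big(AB(y)\big)\qquad\text{for all }y\in\cube^n .
\]
This is the dual form of the standard model of semidefinite extended formulations~\cite{LRS15}. It covers linear programs and SoS proofs with arbitrary new variables (Section~\ref{sec:prelim}). The SoS hierarchy of degree $2d$ is the case $B=uu^\top$, where $u(y)$ lists the monomials of degree at most $d$. We write $\sos_{2d}(f)$ for its value on $f$.

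\paragraph{Random refutation.}
Algorithms for planted problems typically rest on a certificate that pure noise does not correlate with any candidate solution. The basic example is random 3XOR. There are $\Delta n$ independent equations, each on a uniformly random triple of variables and with a uniformly random right-hand side. With high probability no assignment satisfies more than a $\frac12+O(\Delta^{-1/2})$ fraction. Up to logarithmic factors, SoS degree $n/\Delta^2$ is necessary~\cite{Gri01a,Sch08,KMOW17} and sufficient~\cite{RRS17,GKM22} to certify a value close to $\frac12$. We know of no superpolynomial lower bound for general semidefinite relaxations on such instances.

\paragraph{Constraint satisfaction and polytopes.}
In the worst case, SoS needs linear degree to beat the trivial ratio $7/8$ for Max-3SAT~\cite{Sch08}. The natural conjecture is that every relaxation needs size $2^{\Omega(n)}$. The same is expected for exact descriptions of the classical polytopes of combinatorial optimization.

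\paragraph{Previous work on lower bounds for general relaxations.}
The closest work is that of Lee, Raghavendra and Steurer~\cite{LRS15}. They showed that relaxations of polynomial size are no stronger than SoS of constant degree for constraint satisfaction. Their bounds are $n^{\Omega(\log n/\log\log n)}$ for beating $7/8$, and $2^{\Omega(n^{2/13})}$ for the cut polytope. For the matching polytope, Braun et al.~\cite{BBH16} gave an exponential bound for symmetric relaxations.

More is known for linear programs. The cut and matching polytopes need size $2^{\Omega(n)}$~\cite{FMP12,Rot14}. Kothari, Meka and Raghavendra~\cite{KMR17}, improving on~\cite{CLRS13}, proved a bound of $2^{n^{\delta}}$ for beating $7/8$, for a constant $\delta>0$. Brown-Cohen and Raghavendra~\cite{BR20} proved a bound of $\exp(n^{1/3-o(1)})$ for refuting random 3SAT with linearly many clauses.

\subsection{Results}

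For $b\in\cube^n$ let $f_b(y)=f(b_1y_1,\dots,b_ny_n)$. We call $f_b$ a \emph{sign change} of $f$. The noise operator $T_\rho$ multiplies each multilinear monomial of degree $j$ by $\rho^j$.

\begin{theorem}[Optimality on every instance]\label{thm:instance}
Let $1\le d\le n$ and $\rho=1/(300\sqrt{\ln(en/d)})$. Let $f\colon\cube^n\to[0,1]$ have degree at most $2d$, and let $\gamma\le1$. Suppose that a relaxation of size at most $2^{d/4}$ certifies $f_b\le\gamma$ for at least a $2^{-d/4}$ fraction of all $b$. Then
\[
\sos_{2d}(T_\rho f)\le\gamma+3\cdot2^{-d}.
\]
\end{theorem}

If $f-\E f$ is homogeneous of degree $t$, the conclusion reads
\[
\sos_{2d}(f)-\E f\le\rho^{-t}\big(\gamma-\E f+3\cdot 2^{-d}\big).
\]
The loss $\rho^{-t}$ is $O(\log n)^{t/2}$, and for fixed $t$ it is a constant when $d=\Omega(n)$. The relaxation may depend on $f$. It has to serve many $b$, because the single bound $f\le\max f$ has a relaxation of size $1$. The theorem uses no gadget, so it applies to every input distribution that is invariant under sign changes.

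\begin{corollary}[Random refutation]\label{cor:random}
There is $c>0$ such that the following holds for $2\le\Delta\le\sqrt n/\ln^2n$. Let $f$ be the fraction of satisfied equations in random 3XOR with $\Delta n$ equations. A relaxation of size at most $\exp(cn/(\Delta^2\ln\Delta))$ certifies $f\le\frac12+c(\ln\Delta)^{-3/2}$ with probability $o(1)$. This holds even if the relaxation is chosen after seeing the triples.
\end{corollary}

By~\cite{RRS17,GKM22}, the exponent is optimal up to a factor $\mathrm{polylog}(n)$.

In the worst case we can avoid the noise by adding unused variables. Let $f$ be a function of $m$ variables and let $x\in[k]^m$. Define a function of $km$ variables by $f^x(y)=f(y_{1,x_1},\dots,y_{m,x_m})$.

\begin{theorem}[Lifting]\label{thm:lifting}
Let $1\le d\le m/2$ and $k\ge2(20m/d)^{16}$. Let $f\colon\cube^m\to[0,1]$ have degree at most $2d$, and let $\gamma\le1$. If a relaxation of size $r$ certifies $f^x\le\gamma$ for all $x\in[k]^m$, then
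\[
\sos_{2d}(f)\le\gamma+r\,(k/2)^{-d/8}.
\]
\end{theorem}

Conversely, an SoS proof of degree $2d$ for $f$ gives a relaxation of size $k^{2d}$ for all the $f^x$. So the exponent is tight up to a constant factor. When $d=\Omega(m)$, a constant $k$ suffices.

\begin{corollary}[Constraint satisfaction]\label{cor:csp}
Fix $0<\eps<1/16$. A relaxation that certifies $f\le1-\eps$ for all Max-3SAT instances $f$ on $n$ variables with optimum at most $\frac78+\eps$ has size $2^{\Omega(n)}$. The same holds for Max-3XOR with $\frac12$ in place of $\frac78$.
\end{corollary}

To our knowledge this is new even for linear programs.

\begin{theorem}[Polytopes]\label{thm:polytopes}
Let $P$ be the cut polytope, the perfect matching polytope ($n$ even) or the traveling salesman polytope of $K_n$. If $P$ is a linear image of an affine slice of $\Sp^r$, then $r\ge2^{\Omega(n)}$.
\end{theorem}

All of these bounds are optimal up to the constant in the exponent. An exponential bound for the matching polytope may have been announced independently in 2026. We could not confirm this, and we claim no priority for that case.

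Two limitations should be stated. First, we do not know whether Theorem~\ref{thm:instance} holds with $\rho$ close to $1$. In particular, Corollary~\ref{cor:random} concerns strong refutation only. Second, the input enters our relaxations through the objective. The estimation programs of~\cite{ST21} also use the data in their constraints, and we prove no lower bound for that model.

\section{Techniques}

Suppose that $\gamma-f=\tr(AB)$. If $B$ were close to $QQ^\top$ for a matrix polynomial $Q$ of low degree, then $\gamma-f$ would be close to the sum of squares $\|A^{1/2}Q\|_F^2$. This plan is due to~\cite{LRS15}, where $Q$ comes from an entropy argument and its degree is polynomial in the inverse of the error. Exponential lower bounds need exponentially small error.

We build $Q$ one variable at a time. Take a single variable $z$ and a psd function $P(z)$. Write $P(z)^{1/2}=c_0+zc_1$. Then
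\[
P(z)=\begin{pmatrix}I& zI\end{pmatrix}
\begin{pmatrix}c_0^2&c_0c_1\\c_1c_0&c_1^2\end{pmatrix}
\begin{pmatrix}I\\ zI\end{pmatrix}.
\]
This trades the variable $z$ for a psd matrix of twice the size. The new matrix depends on the remaining variables in a complicated way, but it is still a psd function of them. We can therefore repeat the step. Moreover, the identity above is linear in the new matrix. So the averaging over later variables, which comes from the noise or from the gadget, can be postponed until their turn. Each variable is smoothed just before its square root is taken.

To show that the result has essentially low degree, we multiply $c_1$ by a large weight $\sqrt\kappa$. The main estimate says that a Schatten norm of the weighted matrix still does not increase, because the smoothing pays for the weight. After all steps, the coefficients of degree $j$ have decayed like $\kappa^{-j/2}$. The induction is modeled on the proof of the hypercontractive inequality and of its matrix version~\cite{BRW08,OD14}. The estimates for square roots are relatives of the Powers--St{\o}rmer inequality~\cite{PS70}.

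The final matrix has $\binom nj$ block rows of degree $j$, and the choice of norm determines what this number costs. For gadgets such as the pattern matrices of~\cite{She11,LRS15}, the Frobenius norm suffices, since a larger gadget allows a larger $\kappa$. Noise does not give us that much room. There we use the Schatten norm of order $q=1+1/\ln(en/d)$, for which the cost is only $e^j$ when $j\ge d$. This choice is the source of the logarithm in Theorem~\ref{thm:instance}.

\section{Preliminaries}\label{sec:prelim}

All matrices are real, and $\|M\|_\infty$ is the largest absolute value of an entry. We write $\chi_S(y)=\prod_{i\in S}y_i$. For a matrix-valued function we put $\|Q\|_{L^p}=(\E\|Q\|_F^p)^{1/p}$.

\subsection{Relaxations and new variables}

Suppose we introduce $N$ new variables, each an arbitrary function of $y$, together with $N$ polynomial axioms that hold for all $y$. Let $u(y)$ list the monomials of degree at most $\ell/2$ in the old and new variables. Let $g$ range over the products of at most $\ell$ axioms, and put $B=\bigoplus_g g\,uu^\top$. This is a relaxation of size $(n+N)^{O(\ell)}$, and it certifies every bound that has a degree-$\ell$ proof from the axioms. In particular, the model contains the linearization of~\cite{ST21} whenever the monomials and axioms are fixed before the objective.

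A \emph{psd factorization of size $r$} of a matrix $M$ is a representation $M(x,y)=\tr(A_xB_y)$ with $A_x,B_y\in\Sp^r$. The next fact follows from semidefinite duality.

\begin{fact}[\cite{FMP12,GPT13}]\label{fact:dual}
Let $K$ be an affine slice of $\Sp^r$ and let $Y_y\in K$. Let $h_x$ be affine functions that are nonnegative on $K$. Then the matrix $h_x(Y_y)$ has a psd factorization of size $r+1$, with $B_y=Y_y\oplus1$.
\end{fact}

We also use the following rescaling, whose idea goes back to~\cite{BDP15}. The proof is in Appendix~\ref{app:toolkit}.

\begin{lemma}\label{lem:scale}
If a finite matrix $M$ has a psd factorization of size $r$, then it has one with $\tr A_x\le\|M\|_\infty$ and $\tr B_y\le r$ for all $x$ and $y$.
\end{lemma}

\subsection{Pseudo-expectations}

Let $\Sigma$ be a finite set. A function on $\Sigma^m$ has \emph{degree} at most $d$ if it is a sum of functions of $d$ coordinates. A \emph{pseudo-expectation of degree $2d$} is a linear functional $\pE$ on the functions of degree at most $2d$ such that $\pE1=1$ and $\pE g^2\ge0$ whenever $\deg g\le d$. We let $\sos_{2d}(f)$ be the maximum of $\pE f$ over all of them.

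If $\Sigma=\cube^w$, then every character $\chi$ of degree at most $2d$ satisfies $|\pE\chi|\le1$. To see this, write $\chi=\chi'\chi''$ with factors of degree at most $d$ and expand $\pE(\chi'\pm\chi'')^2\ge0$.

We rely on these known lower bounds.

\begin{fact}\label{fact:sos}\leavevmode
\begin{enumerate}
\item[(a)] \cite{KMOW17} There is $c_0>0$ such that for $2\le\Delta\le\sqrt n/\ln^2n$ and $d=\lfloor c_0n/(\Delta^2\ln\Delta)\rfloor$, random 3XOR with $\Delta n$ equations has $\sos_{2d}(f)=1$ with probability $1-o(1)$.
\item[(b)] \cite{Gri01a,Sch08} For every $\eps>0$ there is $0<\beta\le1/2$ such that for all large $m$ some Max-3SAT instance on $m$ variables has optimum at most $\frac78+\eps$ and $\sos_{2\lfloor\beta m\rfloor}(f)=1$. The same holds for Max-3XOR with $\frac12+\eps$.
\item[(c)] \cite{Gri01b} For large odd $m$, some pseudo-expectation of degree $2\lfloor m/4\rfloor$ on $\cube^m$ has $\pE(\sum_iz_i)^2=0$.
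\item[(d)] \cite{Gri01a,Sch08} Consider a graph on $m$ vertices with bounded degree and edge expansion $\Omega(1)$. Put a Boolean variable on each edge, and prescribe the parity of the incident variables at each vertex. Then some pseudo-expectation of degree $\Omega(m)$ assigns $0$ to the indicator that the constraint at $v$ fails, for every vertex $v$.
\end{enumerate}
\end{fact}

\section{Low-degree squares via tensorization}\label{sec:tensor}

Let $G$ be a matrix with $r\times r$ blocks $G[\alpha,\beta]$, where $\alpha,\beta\in J$. For $u\in\R^J$ we write
\[
G\langle u\rangle=\sum_{\alpha,\beta}u_\alpha u_\beta\,G[\alpha,\beta].
\]
Fix a \emph{feature map} $v\colon\Sigma\to\R^J$. A \emph{Gram matrix} of $P\colon\Sigma\to\Sp^r$ is a psd matrix $G$ with $G\langle v(s)\rangle=P(s)$ for all $s$.

\begin{definition}
A \emph{channel} consists of a finite probability space $(Y,\nu)$, a random \emph{pointer} $x$ in a finite set $X$, and a distribution $\nu_{x,s}$ on $Y$ for every $x\in X$ and $s\in\Sigma$. We write $\nu_{x,s}B$ for the mean of $B$ under $\nu_{x,s}$.

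The channel is \emph{$q$-contractive} for $v$ if for every $r$ and every $B\colon Y\to\Sp^r$ the functions $s\mapsto\nu_{x,s}B$ have Gram matrices $G_x$ with
\[
\E_x\tr G_x^q\le\E_{y\sim\nu}\tr B(y)^q .
\]
\end{definition}

The \emph{$m$-th power} of a channel has the space $(Y^m,\nu^{\otimes m})$, independent pointers $x=(x_1,\dots,x_m)$, and the distributions $\nu_{x,z}=\bigotimes_i\nu_{x_i,z_i}$ for $z\in\Sigma^m$. Its feature map is $z\mapsto\bigotimes_iv(z_i)$.

\begin{theorem}\label{thm:tensor}
Every power of a $q$-contractive channel is $q$-contractive.
\end{theorem}

\begin{proof}
We use induction on $m$. Let $B\colon Y^m\to\Sp^r$, and write $y=(y_1,y')$, $x=(x_1,x')$ and $z=(z_1,z')$. For each fixed $y'$, the hypothesis gives Gram matrices $H_{x_1}(y')$ of $z_1\mapsto\nu_{x_1,z_1}B(\cdot,y')$ with
\[
\E_{x_1}\tr H_{x_1}(y')^q\le\E_{y_1}\tr B(y_1,y')^q .
\]
For each fixed $x_1$, the map $H_{x_1}$ is a psd function on $Y^{m-1}$. By induction, the functions $z'\mapsto\nu_{x',z'}H_{x_1}$ have Gram matrices $G_{x_1,x'}$ with
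\[
\E_{x'}\tr G_{x_1,x'}^q\le\E_{y'}\tr H_{x_1}(y')^q .
\]
Together these two inequalities give the required bound. Finally, $H\mapsto H\langle v(z_1)\rangle$ is linear, so it commutes with averaging over $y'$. Therefore
\[
G_{x_1,x'}\Big\langle\bigotimes_iv(z_i)\Big\rangle=(\nu_{x',z'}H_{x_1})\langle v(z_1)\rangle=\nu_{x,z}B.\qedhere
\]
\end{proof}

We need two kinds of channels. The \emph{noise channel} has $Y=\Sigma=\cube$, uniform $\nu$ and no pointer, and $\nu_s$ has mean $\rho s$. Its $n$-th power sends $B$ to $T_\rho B$.

\begin{lemma}\label{lem:noise}
Let $1<q\le2$, $\kappa\ge1$ and $\rho>0$ satisfy $8\kappa^q\rho^2\le q-1$. Then the noise channel is $q$-contractive for $v(s)=(1,\kappa^{-1/2}s)$.
\end{lemma}

\begin{definition}
A channel is a \emph{gadget of strength $\Lambda$} if there are distributions $\nu_{x,*}$ on $Y$ such that every $h\colon Y\to\R$ satisfies
\begin{equation}\label{eq:gadget}
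\E_x\Big[(\nu_{x,*}h)^2+\Lambda\sum_{s\in\Sigma}(\nu_{x,s}h-\nu_{x,*}h)^2\Big]\le\E_\nu h^2 .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:gadget}
Let $|\Sigma|\le8$, $\Lambda\ge32$ and $\kappa=\sqrt{\Lambda/32}$. Index the features by $J=\{*\}\cup\Sigma$, with $v_*=1$ and $v_{s'}(s)=\kappa^{-1/2}\mathbf 1[s=s']$. Then every gadget of strength $\Lambda$ is $2$-contractive for $v$.
\end{lemma}

Both lemmas are matrix computations, and we prove them in Appendix~\ref{app:toolkit}.

\section{Random refutation}

\subsection{Noisy psd functions are low-degree squares}

\begin{theorem}\label{thm:structure}
Let $1\le d\le n$, $\kappa\ge100$ and $0<\rho\le1/(3\kappa\sqrt{\ln(en/d)})$. Let $B\colon\cube^n\to\Sp^r$ satisfy $\tr B\le r$ everywhere. Then there is a rectangular matrix polynomial $Q$ of degree at most $d$ with
\[
\|T_\rho B-QQ^\top\|_{L^2}\le3r^2\kappa^{-d/4}.
\]
\end{theorem}

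\begin{proof}
Put $q=1+1/\ln(en/d)$. Then $q\le2$ and $8\kappa^q\rho^2\le q-1$. By Lemma~\ref{lem:noise} and Theorem~\ref{thm:tensor}, the function $T_\rho B$ has a Gram matrix $G$ for the features $\kappa^{-|S|/2}\chi_S$, and $\tr G^q\le\E\tr B^q\le r^q$. Write $G=CC^\top$, let $C_S$ be the block rows of $C$, and put
\[
W_j=\kappa^{-j/2}\sum_{|S|=j}\chi_S\,C_S,\qquad W=\sum_jW_j .
\]
Then $WW^\top=T_\rho B$. In particular $\|W(z)\|_F^2\le r$ for all $z$.

Let $G_j$ be the principal submatrix of $G$ on the sets of size $j$. Its order is $r\binom nj$, and its Schatten $q$-norm is at most $r$. For $j\ge d$, H\"older's inequality and $\binom nj\le(en/d)^j$ give
\[
\|W_j\|_{L^2}^2=\kappa^{-j}\tr G_j\le\kappa^{-j}\Big(r\binom nj\Big)^{1-1/q}r\le\kappa^{-j}r^2\binom nj^{q-1}\le r^2(e/\kappa)^j .
\]
Bonami's inequality~\cite{OD14} states that $\|W_j\|_{L^4}\le3^{j/2}\|W_j\|_{L^2}$. It extends from scalars to the Frobenius norm by Minkowski's inequality. So the tail $V=\sum_{j>d}W_j$ satisfies
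\[
\|V\|_{L^4}\le r\sum_{j>d}(3e/\kappa)^{j/2}\le r(3e/\kappa)^{d/2}\le r\kappa^{-d/4}.
\]
Take $Q=W-V$. Then $T_\rho B-QQ^\top=WV^\top+VW^\top-VV^\top$. The $L^2$ norm of this function is at most $2\sqrt r\,\|V\|_{L^4}+\|V\|_{L^4}^2\le3r^2\kappa^{-d/4}$.
\end{proof}

\subsection{From relaxations to SoS proofs}

A pseudo-expectation can amplify a small $L^2$ error. After a random sign change it does not, and this is where we use the many sign changes.

\begin{theorem}\label{thm:general}
Let $d,\kappa,\rho$ be as in Theorem~\ref{thm:structure}, and let $\deg f\le2d$. Suppose that a relaxation of size $r$ certifies $f_b\le\gamma$ for all $b$ in a set $\mathcal G\subseteq\cube^n$ of density $\delta>0$. Then
\[
\sos_{2d}(T_\rho f)\le\gamma+3r^2\kappa^{-d/4}\delta^{-1/2}\|\gamma-f\|_\infty .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:scale} we have $\gamma-f_b(y)=\tr(A_bB(y))$ for $b\in\mathcal G$, with $\tr A_b\le\|\gamma-f\|_\infty$ and $\tr B\le r$. Let $Q$ be given by Theorem~\ref{thm:structure}, and put $R=T_\rho B-QQ^\top$. Apply $T_\rho$ to the factorization and substitute $y=bz$, the coordinatewise product. This gives
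\[
\gamma-T_\rho f(z)=\big\|A_b^{1/2}Q(bz)\big\|_F^2+\tr\big(A_bR(bz)\big).
\]
The last term has degree at most $2d$ in $z$, because the other terms do. So for every pseudo-expectation of degree $2d$,
\[
\gamma-\pE\,T_\rho f\ge\tr(A_bZ_b),\qquad\text{where}\quad Z_b=\sum_{|S|\le2d}\pE[\chi_S]\,\chi_S(b)\,\widehat R(S).
\]
Since $|\pE\chi_S|\le1$, Parseval's identity gives $\E_b\|Z_b\|_F^2\le\|R\|_{L^2}^2$ for uniform $b\in\cube^n$. Hence some $b\in\mathcal G$ has $\|Z_b\|_F\le\delta^{-1/2}\|R\|_{L^2}$. For this $b$, we finish with $|\tr(A_bZ_b)|\le\tr(A_b)\,\|Z_b\|_F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
Apply Theorem~\ref{thm:general} with $\kappa=100$. Since $0\le f\le\gamma\le1$, the error is at most $3\cdot2^{d/2}\cdot10^{-d/2}\cdot2^{d/8}\le3\cdot2^{-d}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Take $d$ from Fact~\ref{fact:sos}(a) and $\rho$ from Theorem~\ref{thm:instance}. Then $d=\Omega(\ln^3n)$ and $\ln(en/d)=O(\ln\Delta)$. For small $c$, the relaxation therefore has size at most $2^{d/4}$, and $\gamma=\frac12+c(\ln\Delta)^{-3/2}$ is at most $\frac12+\rho^3/4$.

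The function $f-\frac12$ is homogeneous of degree $3$. So whenever $\sos_{2d}(f)=1$ and $n$ is large,
\[
\sos_{2d}(T_\rho f)=\tfrac12+\tfrac12\rho^3>\gamma+3\cdot2^{-d}.
\]
By Theorem~\ref{thm:instance}, the relaxation then certifies $f_b\le\gamma$ for less than a $2^{-d/4}$ fraction of all $b$. A uniformly random sign change preserves both the triples and the distribution of $f$. Thus the success probability is at most $o(1)+2^{-d/4}=o(1)$.
\end{proof}

\section{Constraint satisfaction}

We prove the lifting theorem for general gadgets, since the matching polytope requires this.

\begin{theorem}\label{thm:gadgetlift}
Let $1\le d\le m/2$ and $|\Sigma|\in\{2,8\}$, and fix a gadget of strength $\Lambda\ge(20m/d)^{16}$. Let $M$ be a matrix on $X^m\times Y^m$ with a psd factorization of size $r$. Suppose that
\[
F(z)=\E_x\,\E_{y\sim\nu_{x,z}}M(x,y)
\]
has degree at most $2d$. Then every pseudo-expectation of degree $2d$ on $\Sigma^m$ satisfies
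\[
\pE F\ge-r\,\|M\|_\infty\,\Lambda^{-d/8}.
\]
\end{theorem}

\begin{proof}
Rescale the factorization by Lemma~\ref{lem:scale}, and put $K=r\|M\|_\infty$ and $\kappa=\sqrt{\Lambda/32}$. By Lemma~\ref{lem:gadget} and Theorem~\ref{thm:tensor}, the functions $z\mapsto\nu_{x,z}B$ have Gram matrices $G_x$ with $\E_x\|G_x\|_F^2\le r^2$. The features are indexed by partial assignments $\alpha\in(\{*\}\cup\Sigma)^m$. If $\alpha$ fixes $|\alpha|$ coordinates, its feature is
\[
v_\alpha(z)=\kappa^{-|\alpha|/2}\,\mathbf 1[z\text{ extends }\alpha].
\]
The matrix $\Gamma_{\alpha\beta}=\E_x\tr(A_xG_x[\alpha,\beta])$ is psd, and $F=\sum_{\alpha,\beta}\Gamma_{\alpha\beta}v_\alpha v_\beta$. By Cauchy--Schwarz, $|\Gamma_{\alpha\beta}|\le K$.

Let $F_d$ be the part of this sum with $|\alpha|,|\beta|\le d$. It is a sum of squares of functions of degree at most $d$, so $\pE F_d\ge0$. Each $z$ extends exactly $\binom mj$ partial assignments of size $j$. With $\theta=em/(d\sqrt\kappa)\le1/2$, we get
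\[
\sum_\alpha v_\alpha(z)=(1+\kappa^{-1/2})^m\le e^d,\qquad
\sum_{|\alpha|>d}v_\alpha(z)\le\sum_{j>d}\theta^j\le\theta^d .
\]
Hence $\|F-F_d\|_\infty\le2K(e\theta)^d$.

Identify $\Sigma$ with $\cube$ or $\cube^3$. The number of characters of degree at most $2d$ is at most $8^{2d}\sum_{j\le2d}\binom mj\le(4em/d)^{2d}$. The function $F-F_d$ has degree at most $2d$, and each character has pseudo-expectation in $[-1,1]$. By Cauchy--Schwarz and Parseval,
\[
|\pE(F-F_d)|\le(4em/d)^d\cdot2K(e\theta)^d\le K\big(8e^3(m/d)^2\kappa^{-1/2}\big)^d .
\]
Since $8e^3\cdot32^{1/4}<400$, this is at most $K\big((20m/d)^2\Lambda^{-1/4}\big)^d\le K\Lambda^{-d/8}$.
\end{proof}

The \emph{index gadget} has $\Sigma=\cube$, the uniform measure $\nu$ on $Y=\cube^k$, and a uniform pointer $x\in[k]$. Its distribution $\nu_{x,s}$ is $\nu$ conditioned on $y_x=s$. With $\nu_{x,*}=\nu$ we have $\nu_{x,s}h-\nu_{x,*}h=s\,\widehat h(\{x\})$. By Parseval, this gadget has strength $k/2$.

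\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Apply Theorem~\ref{thm:gadgetlift} to the index gadget and $M(x,y)=\gamma-f^x(y)$. Here $F=\gamma-f$ and $\|M\|_\infty\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:csp}]
Take $\beta$ from Fact~\ref{fact:sos}(b), and put $k=\lceil2(40/\beta)^{16}\rceil$, $m=\lfloor n/k\rfloor$ and $d=\lfloor\beta m\rfloor$. Let $f$ be the instance from that fact, and fix the $n-km$ leftover variables arbitrarily. Every $f^x$ is an instance of the same problem with the same optimum. Theorem~\ref{thm:lifting} gives $1\le1-\eps+r(k/2)^{-d/8}$, so $r\ge2^{\Omega(n)}$.
\end{proof}

\section{Polytopes}

We now prove Theorem~\ref{thm:polytopes}. By Fact~\ref{fact:dual}, it suffices to find valid inequalities and points of the polytope whose matrix of slacks has no small psd factorization. Each polytope projects from, or is a face of, the corresponding polytope with more vertices. So it is enough to treat an arithmetic progression of values of $n$.

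\subsection{The cut polytope}

The cut polytope is affinely equivalent to the convex hull of the points $(y_iy_j)_{i<j}$ with $y\in\cube^n$. Let $n=km$ with $m$ odd. The matrix $M(x,y)=(\sum_iy_{i,x_i})^2-1$ is nonnegative, and each row is affine in these coordinates. For the index gadget we get $F(z)=(\sum_iz_i)^2-1$. By Fact~\ref{fact:sos}(c), we can have $\pE F=-1$ with $d=\lfloor m/4\rfloor$. For a large constant $k$, Theorem~\ref{thm:gadgetlift} gives size at least $(k/2)^{d/8}/m^2=2^{\Omega(n)}$.

\subsection{Matchings and tours}

Every perfect matching has at least one edge leaving each vertex set $U$ of odd size. We embed a parity system in the slacks of these inequalities. Parity systems on expanders were used for extension complexity before, in~\cite{GJW18}.

\paragraph{The gadget.}
Let $\Sigma$ consist of the eight subsets of $[4]$ of even size. For each of the three pairings $\mu$ of $[4]$, let $\pi_\mu$ be uniform on the four sets that are unions of pairs of $\mu$. Let $\pi=\E_\mu\pi_\mu$. It gives mass $1/4$ to each of $\emptyset$ and $[4]$, and mass $1/12$ to each set of size two.

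Take $Y=\Sigma^k$ and $\nu=\pi^{\otimes k}$. The pointer $x=(i,\mu_1,\dots,\mu_k)$ consists of a uniform index $i\in[k]$ and independent uniform pairings. Under $\nu_{x,s}$ we set $y_i=s$, and draw $y_j\sim\pi_{\mu_j}$ independently for $j\ne i$.

\begin{lemma}\label{lem:matchgadget}
This channel is a gadget of strength $k/24$.
\end{lemma}

\begin{proof}
First let $g\colon\Sigma\to\R$ have $\E_\pi g=0$. Let $b_\mu$ be the average of $g$ on the two pairs of $\mu$. Then $\pi_\mu g=(b_\mu-\E_\mu b_\mu)/2$. So $\pi_\mu g$ has mean zero, and
\[
\E_\mu(\pi_\mu g)^2\le\tfrac14\E_\mu b_\mu^2\le\tfrac1{24}\sum_{|s|=2}g(s)^2\le\tfrac12\E_\pi g^2 .
\]

Now let $h=\sum_{S\subseteq[k]}h_S$ be the orthogonal (Efron--Stein) decomposition of $h\colon Y\to\R$ under $\nu$. For fixed $i$, regard $\Pi_ih=\nu_{x,s}h$ as a function of $(\mu_j)_{j\ne i}$ and of $s\sim\pi$. The operator $\Pi_i$ acts as $g\mapsto\pi_\mu g$ on each coordinate $j\ne i$, and as the identity on coordinate $i$. So the functions $\Pi_ih_S$ are orthogonal, and $\|\Pi_ih_S\|^2\le2^{-|S\setminus\{i\}|}\|h_S\|^2$.

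Put $\nu_{x,*}=\E_{s\sim\pi}\nu_{x,s}$. Then $\nu_{x,*}h=\sum_{S\not\ni i}\Pi_ih_S$, so
\[
\E_x(\nu_{x,*}h)^2\le(\E h)^2+\tfrac12\Var h .
\]
Since $\pi(s)\ge1/12$ for all $s$, we also have
\[
\E_x\sum_s(\nu_{x,s}h-\nu_{x,*}h)^2\le\frac{12}k\sum_S|S|\,2^{1-|S|}\|h_S\|^2\le\frac{12}k\Var h .
\]
These two bounds give~\eqref{eq:gadget} with $\Lambda=k/24$.
\end{proof}

\paragraph{The embedding.}
Take a $4$-regular graph with $m$ vertices and edge expansion $\Omega(1)$. Delete one edge $uu'$, and call the result $H$. All cuts of the original graph have even size, so the expansion drops by a factor of at most $2$. Attach pendant edges $ua$ and $u'b$ to two new vertices $a$ and $b$. Number the four edges at each vertex $w\in V(H)$.

We work in the complete graph on $\{a,b\}\cup(V(H)\times[k]\times[4])$, so $n=4km+2$. Each $w\in V(H)$ has its own copy of the gadget.
\begin{itemize}
\item A point $y\in Y^m$ defines the odd set $U_y=\{a\}\cup\{(w,j,p):p\in y_{w,j}\}$.
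\item A pointer $x\in X^m$ defines a perfect matching $P_x$. For $j\ne i_w$, the four vertices $(w,j,\cdot)$ are paired according to $\mu_{w,j}$. If the $p$-th edge at $w$ is the $p'$-th edge at $w'$, then $(w,i_w,p)$ is matched to $(w',i_{w'},p')$. The two remaining vertices correspond to the pendant edges, and are matched to $a$ and $b$.
\end{itemize}
Let $M(x,y)$ be the number of edges of $P_x$ that leave $U_y$, minus one. This is a matrix of slacks, and $\|M\|_\infty\le n$.

View $z\in\Sigma^m$ as choosing an even set $z_w$ of edges at each $w$. Call an edge of $H$ \emph{bad} if exactly one endpoint chooses it. Call $ua$ bad if $u$ does not choose it, and $u'b$ bad if $u'$ chooses it. Under $\nu_{x,z}$, no edge inside a group $(w,j,\cdot)$ leaves $U_y$. The other edges of $P_x$ leave $U_y$ exactly when they correspond to bad edges. Therefore
\[
F(z)=\#\{\text{bad edges}\}-1,
\]
which has degree at most $2$.

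\paragraph{The pseudo-expectation.}
Put Boolean variables $\xi_e$ on the edges of $H$, and set $\xi_{ua}=1$ and $\xi_{u'b}=0$. Require the four values at each $w\in V(H)$ to have even sum. Fact~\ref{fact:sos}(d) gives a pseudo-expectation of degree $\Omega(m)$ for this system.

Let $z_w$ be the unique even set that agrees with $\xi$ on the first three edges at $w$. It depends on at most three variables. So we obtain a pseudo-expectation of degree $2d$ on $\Sigma^m$ with $d=\Omega(m)$. An edge can be bad only if the constraint at one of its endpoints in $H$ fails. This implication involves at most seven variables, and a nonnegative function of seven variables is a square of degree at most seven. Hence each edge is bad with pseudo-probability $0$, and $\pE F=-1$.

For a large constant $k$, Theorem~\ref{thm:gadgetlift} and Lemma~\ref{lem:matchgadget} show that every psd factorization of $M$ has size at least $(k/24)^{d/8}/n=2^{\Omega(n)}$. This settles the matching polytope. That polytope is a linear image of a face of the traveling salesman polytope on $O(n)$ cities~\cite{Yan91}, which completes the proof of Theorem~\ref{thm:polytopes}. \qed

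\begin{thebibliography}{KMOW17}
\small
\bibitem[BBH+16]{BBH16} G.~Braun, J.~Brown-Cohen, A.~Huq, S.~Pokutta, P.~Raghavendra, A.~Roy, B.~Weitz, and D.~Zink, \emph{The matching problem has no small symmetric SDP}, SODA 2016.
\bibitem[BDP15]{BDP15} J.~Bri\"et, D.~Dadush, and S.~Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math. Program. 153 (2015).
\bibitem[Bha97]{Bha97} R.~Bhatia, \emph{Matrix analysis}, Springer, 1997.
\bibitem[BR20]{BR20} J.~Brown-Cohen and P.~Raghavendra, \emph{Extended formulation lower bounds for refuting random CSPs}, SODA 2020.
\bibitem[BRW08]{BRW08} A.~Ben-Aroya, O.~Regev, and R.~de Wolf, \emph{A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs}, FOCS 2008.
\bibitem[CLRS13]{CLRS13} S.~O. Chan, J.~R. Lee, P.~Raghavendra, and D.~Steurer, \emph{Approximate constraint satisfaction requires large LP relaxations}, FOCS 2013.
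\bibitem[FMP+12]{FMP12} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de Wolf, \emph{Linear vs.\ semidefinite extended formulations: exponential separation and strong lower bounds}, STOC 2012.
\bibitem[GJW18]{GJW18} M.~G\"o\"os, R.~Jain, and T.~Watson, \emph{Extension complexity of independent set polytopes}, SIAM J. Comput. 47 (2018).
\bibitem[GKM22]{GKM22} V.~Guruswami, P.~K. Kothari, and P.~Manohar, \emph{Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random}, STOC 2022.
\bibitem[GPT13]{GPT13} J.~Gouveia, P.~A. Parrilo, and R.~R. Thomas, \emph{Lifts of convex sets and cone factorizations}, Math. Oper. Res. 38 (2013).
\bibitem[Gri01a]{Gri01a} D.~Grigoriev, \emph{Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity}, Theoret. Comput. Sci. 259 (2001).
\bibitem[Gri01b]{Gri01b} D.~Grigoriev, \emph{Complexity of Positivstellensatz proofs for the knapsack}, Comput. Complexity 10 (2001).
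\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer, \emph{Sum of squares lower bounds for refuting any CSP}, STOC 2017.
\bibitem[KMR17]{KMR17} P.~K. Kothari, R.~Meka, and P.~Raghavendra, \emph{Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs}, STOC 2017.
\bibitem[LRS15]{LRS15} J.~R. Lee, P.~Raghavendra, and D.~Steurer, \emph{Lower bounds on the size of semidefinite programming relaxations}, STOC 2015.
\bibitem[O'D14]{OD14} R.~O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.
\bibitem[PS70]{PS70} R.~T. Powers and E.~St{\o}rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970).
\bibitem[Rot14]{Rot14} T.~Rothvoss, \emph{The matching polytope has exponential extension complexity}, STOC 2014.
\bibitem[RRS17]{RRS17} P.~Raghavendra, S.~Rao, and T.~Schramm, \emph{Strongly refuting random CSPs below the spectral threshold}, STOC 2017.
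\bibitem[Sch08]{Sch08} G.~Schoenebeck, \emph{Linear level Lasserre lower bounds for certain $k$-CSPs}, FOCS 2008.
\bibitem[She11]{She11} A.~A. Sherstov, \emph{The pattern matrix method}, SIAM J. Comput. 40 (2011).
\bibitem[ST21]{ST21} D.~Steurer and S.~Tiegel, \emph{SoS degree reduction with applications to clustering and robust moment estimation}, SODA 2021.
\bibitem[Yan91]{Yan91} M.~Yannakakis, \emph{Expressing combinatorial optimization problems by linear programs}, J. Comput. System Sci. 43 (1991).
\end{thebibliography}

\appendix
\section{Matrix toolkit}\label{app:toolkit}

\subsection{Rescaling}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
We may assume that $M\ne0$. Compress all factors to the sum of the ranges of the $B_y$. Then the convex hull of the $B_y$ contains a positive definite matrix. Let $\bar B$ maximize the determinant over this hull. Replace $B_y$ by $\bar B^{-1/2}B_y\bar B^{-1/2}$ and $A_x$ by $\bar B^{1/2}A_x\bar B^{1/2}$, so that the maximizer becomes $I$.

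The derivative of $\log\det$ at $I$ in the direction $B_y-I$ is at most $0$. This gives $\tr B_y\le\tr I\le r$. Also, $\tr A_x=\tr(A_xI)$ is a convex combination of entries of $M$. Pad with zeros to return to size $r$.
\end{proof}

\subsection{One gadget}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Fix $x$, and put
\[
a=(\nu_{x,*}B)^{1/2},\qquad c_s=(\nu_{x,s}B)^{1/2},\qquad\delta_s=c_s-a,\qquad D_s=c_s^2-a^2 .
\]
We have $D_s=a\delta_s+\delta_sc_s$. The inner product of these two terms is $\tr(\delta_sa\delta_sc_s)\ge0$. Hence
\[
\|a\delta_s\|_F^2+\|\delta_sc_s\|_F^2\le\|D_s\|_F^2 .
\]
Since $\delta_s^2=\delta_sc_s-\delta_sa$ and $\|\delta_sa\|_F=\|a\delta_s\|_F$, it follows that $\|\delta_s^2\|_F^2\le2\|D_s\|_F^2$.

Let $C$ be the block column with blocks $a$ and $\sqrt\kappa\,\delta_s$ for $s\in\Sigma$, and let $G_x=CC^\top$. Then $G_x\langle v(s)\rangle=(a+\delta_s)^2=\nu_{x,s}B$, so $G_x$ is a Gram matrix. It has the same nonzero eigenvalues as $C^\top C=a^2+\kappa\sum_s\delta_s^2$. Therefore
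\begin{align*}
\tr G_x^2&=\|a^2\|_F^2+2\kappa\sum_s\|a\delta_s\|_F^2+\kappa^2\Big\|\sum_s\delta_s^2\Big\|_F^2\\
&\le\|\nu_{x,*}B\|_F^2+(2\kappa+16\kappa^2)\sum_s\|D_s\|_F^2 .
\end{align*}
We have $2\kappa+16\kappa^2\le\Lambda$ and $D_s=\nu_{x,s}B-\nu_{x,*}B$. Summing~\eqref{eq:gadget} over the entries of $B$ gives $\E_x\tr G_x^2\le\E_\nu\tr B^2$.
\end{proof}

\subsection{One noisy bit}

We use three standard facts~\cite[Chapter~V]{Bha97}. The map $P\mapsto P^p$ is operator monotone for $0\le p\le1$, and it reverses the order for $-1\le p\le0$. The function $P\mapsto\tr P^q$ is convex for $q\ge1$. Finally, in an eigenbasis of $P$ with eigenvalues $\lambda_i$, the derivative of $g(P)$ in the direction $D$ has entries $D_{ij}\,\frac{g(\lambda_i)-g(\lambda_j)}{\lambda_i-\lambda_j}$. The quotient means $g'(\lambda_i)$ when $\lambda_i=\lambda_j$.

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
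Write $B(\pm1)=B_0\pm D$, and put $B_\theta=B_0+\theta D$. After restricting to the range of $B_0$, we may assume that $B_0\succ0$. Since $-B_0\preceq D\preceq B_0$, we have
\begin{equation}\label{eq:sandwich}
(1-|\theta|)B_0\preceq B_\theta\preceq2B_0\qquad\text{for }|\theta|\le1 .
\end{equation}
The hypothesis implies $\rho\le1/2$. Put $S_\theta=B_\theta^{1/2}$ and
\[
c_0=\tfrac12(S_\rho+S_{-\rho}),\qquad c_1=\tfrac12(S_\rho-S_{-\rho}).
\]
Then $c_0^2+c_1^2=B_0$. Let $C$ be the block column with blocks $c_0$ and $\sqrt\kappa\,c_1$. The matrix $G=CC^\top$ satisfies $G\langle v(s)\rangle=(c_0+sc_1)^2=B_{\rho s}=\nu_sB$. Its nonzero eigenvalues are those of $H=B_0+(\kappa-1)c_1^2$. With $\phi(\theta)=\tr B_\theta^q$, we must therefore show that
\begin{equation}\label{eq:goal}
\tr H^q-\phi(0)\le\tfrac12\big(\phi(1)+\phi(-1)\big)-\phi(0).
\end{equation}

We compare both sides with one quadratic form. For $P\succ0$, define
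\[
\cE(P)=\big\langle D,(P\otimes I+I\otimes P)^{q-2}D\big\rangle=\sum_{i,j}D_{ij}^2(\lambda_i+\lambda_j)^{q-2},
\]
where the sum is written in an eigenbasis of $P$. This function is decreasing in the psd order and homogeneous of degree $q-2$. Let $\cE_0=\cE(B_0)$.

\emph{The right-hand side.} Let $|\theta|<1$, and work in an eigenbasis of $B_\theta$. By the mean value theorem and~\eqref{eq:sandwich},
\[
\phi''(\theta)=q\sum_{i,j}D_{ij}^2\,\frac{\lambda_i^{q-1}-\lambda_j^{q-1}}{\lambda_i-\lambda_j}\ge q(q-1)\,\cE(B_\theta)\ge q(q-1)2^{q-2}\cE_0\ge\frac{q(q-1)}2\,\cE_0 .
\]
So the right-hand side of~\eqref{eq:goal} is at least $q(q-1)\cE_0/4$.

\emph{The left-hand side.} Let $|\theta|\le\rho$, so that $B_0\preceq2B_\theta$. In an eigenbasis of $B_\theta$, the derivative $\dot S_\theta$ has entries $D_{ij}/(\sqrt{\lambda_i}+\sqrt{\lambda_j})$. Hence
\[
\tr\big(B_0^{q-1}\dot S_\theta^2\big)\le2^{q-1}\tr\big(B_\theta^{q-1}\dot S_\theta^2\big)\le2^{q-1}\sum_{i,j}\frac{\lambda_i^{q-1}D_{ij}^2}{\lambda_i+\lambda_j}\le2^{q-1}\cE(B_\theta)\le2\cE_0 .
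\]
The matrix $c_1/\rho$ is the average of $\dot S_\theta$ over $[-\rho,\rho]$. The function $X\mapsto\tr(B_0^{q-1}X^2)$ is convex on symmetric matrices, so $\tr(B_0^{q-1}c_1^2)\le2\rho^2\cE_0$.

Since $c_1^2\preceq B_0$, we have $H\preceq\kappa B_0$, and so $H^{q-1}\preceq\kappa^{q-1}B_0^{q-1}$. Convexity of $P\mapsto\tr P^q$ now gives
\[
\tr H^q-\phi(0)\le q\tr\big(H^{q-1}(H-B_0)\big)\le q\kappa^q\tr\big(B_0^{q-1}c_1^2\big)\le2q\kappa^q\rho^2\cE_0 .
\]
This is at most $q(q-1)\cE_0/4$, because $8\kappa^q\rho^2\le q-1$. This proves~\eqref{eq:goal}.
\end{proof}

\end{document}
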